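\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[A locally graded $p$-group with cyclic centralizers]{An infinite locally graded $p$-group with cyclic centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every odd prime $p$ we construct an infinite two-generator $p$-group in which every nontrivial element has finite cyclic centralizer and every nontrivial finitely generated subgroup has a quotient of order $p$. Thus an infinite locally graded group need not contain an infinite abelian subgroup. The group is a direct limit of hyperbolic groups, each obtained from the preceding one by killing a large power. We show that this operation preserves a linear bound for the branching of the convex hull of a subgroup in terms of its first homology modulo $p$. The bound holds for all finitely generated subgroups at once, so none of them loses its finite quotients in the limit.
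\end{abstract}
\maketitle

Novikov and Adian~\cite{na} proved that for $m\geq2$ and large odd $n$ the free Burnside group $B(m,n)$ is infinite, while its abelian subgroups are finite. The bound on $n$ for infinitude has been lowered to $665$ by Adian~\cite{adian}, to $557$ by Atkarskaya, Rips, and Tent~\cite{art}, and to $491$ by Judin and Rocca~\cite{jr}. A proof for $377$ is outlined in~\cite{mm}. We do not improve this bound. We ask instead whether an infinite group with only finite abelian subgroups can have many finite quotients.

A group is \emph{locally graded} if each of its nontrivial finitely generated subgroups has a proper subgroup of finite index. This is the customary hypothesis for excluding examples of Burnside type. By the solution of the restricted Burnside problem~\cite{zelmanov}, a locally graded group of finite exponent is locally finite. Every infinite locally finite group has an infinite abelian subgroup, by Hall and Kulatilaka~\cite{hk} and Kargapolov~\cite{kargapolov}, and so does every infinite compact group, by Zelmanov~\cite{compact}. As far as we know, it has been open whether the same holds for locally graded groups. It does not:

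\begin{theorem}
For every odd prime $p$ there is an infinite two-generator $p$-group such that
\begin{enumerate}
\item[(a)] the centralizer of every nontrivial element is a finite cyclic group;
\item[(b)] every nontrivial finitely generated subgroup has a normal subgroup of index $p$.
\end{enumerate}
In particular, this group is locally graded and all its abelian subgroups are finite.
\end{theorem}

The results just quoted show that such a group cannot have finite exponent. The prime $2$ must be excluded, since every infinite $2$-group has an infinite abelian subgroup~\cite{held}. We do not know whether the group can be chosen residually finite.

Each of the two properties is familiar by itself. The residually finite $p$-groups of Golod~\cite{golod}, Olshanskii and Osin~\cite{oo}, and Ershov and Jaikin-Zapirain~\cite{ej} satisfy (b), but these constructions do not bound the abelian subgroups. Killing large odd powers one at a time in a hyperbolic group, as in Gromov~\cite{gromov}, Olshanskii~\cite{olshanskii}, and Delzant~\cite{delzant}, gives (a). The difficulty is that a subgroup may then have no finite quotient, and a single new relation affects infinitely many subgroups. We use the second construction and carry through it an inequality that is uniform over all finitely generated subgroups.

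Fix an odd prime $p$ and put $d(H)=\dim_{\F_p}H/[H,H]H^p$. Let $G=\langle x,y\rangle$ be hyperbolic, with Cayley graph $X$ and distance $|a-b|$. We refer to \cite[Chapters III.H and III.$\Gamma$]{bh} for the basic geometry. Choose $\delta\geq1$ so that the Gromov products on $X\cup\partial X$ satisfy
\begin{equation}\label{eq:hyp}
 (\xi|\zeta)_o\geq\min\{(\xi|\eta)_o,(\eta|\zeta)_o\}-\delta,\qquad
 \bigl|(\xi|\eta)_o-\dist(o,[\xi,\eta])\bigr|\leq\delta,
\end{equation}
and so that for every geodesic triangle, ideal or not, some vertex of $X$ lies within $\delta$ of all three sides. A subgroup is \emph{elementary} if it is finite or virtually cyclic. The limit set $\Lambda(H)$ of a nonelementary subgroup $H$ has no isolated points, and every $H$-orbit in it is dense. A \emph{line} of $H$ is a geodesic with both ends in $\Lambda(H)$, and $Z(H)$ is the set of vertices on such lines. Geodesics between points of $Z(H)$ stay uniformly close to $Z(H)$, and $H$ is quasiconvex exactly when $H\backslash Z(H)$ is finite. A \emph{fork} of $H$ is a vertex within $\delta$ of the three sides of an ideal triangle whose sides are lines of $H$. We write $v(H)$ for the number of $H$-orbits of forks. Another choice of $\delta$ changes $v$ by a bounded factor.

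Call a presentation $G=\langle x,y\mid u_1^{n_1},\ldots,u_i^{n_i}\rangle$, in which each $n_j>1$ is a power of $p$, \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The group $G$ is hyperbolic and $u_j$ has order $n_j$. The complex $E$ obtained from $X$ by attaching one disc for each coset $g\langle u_j\rangle$, along the loop at $g$ labelled $u_j^{n_j}$, is contractible.
\item[(A2)] There is a constant $C$ such that every finitely generated nonelementary subgroup $H$ is quasiconvex and satisfies $v(H)\leq C\,d(H)$.
\end{enumerate}
Since $v(H)\geq1$, condition (A2) gives $H$ a quotient of order $p$. The theorem rests on the following statement.

\begin{proposition}
Let $G$ have an admissible presentation and let $u$ generate a maximal infinite cyclic subgroup. For every sufficiently large power $n$ of $p$, adding the relator $u^n$ gives an admissible presentation.
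\end{proposition}

To prove it, we lift a subgroup of the quotient to a subgroup $H$ of $G$ and count the conjugates of $u^n$ in $H$ that can reduce its homology. A conjugate whose axis runs for a long time without meeting a fork generates a free factor and can be discarded. Each of the others meets many forks, so by (A2) there are at most $d(H)/2$ of them up to conjugacy. In Section~1 we obtain the free factors, in Section~2 we prove the proposition, and in Section~3 we pass to the limit.

We write $O(1)$ for a quantity bounded in terms of $G$ and $u$ alone. It never depends on $n$ or on a subgroup.

\section{Centralizers and necks}

\noindent\textbf{Elements of finite order.} We first record the algebraic consequences of (A1).

\begin{lemma}\label{lem:torsion}
Assume \textup{(A1)}. Every nontrivial element of finite order is conjugate into some $\langle u_j\rangle$, and the centralizer of a nontrivial element of $\langle u_j\rangle$ is $\langle u_j\rangle$. Every elementary subgroup is cyclic.
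\end{lemma}
\begin{proof}
The group acts on $E$, with $\langle u_j\rangle$ rotating its disc. Only the centres of the discs have nontrivial stabilizers, and these are the conjugates of the $\langle u_j\rangle$. By Smith's theorem \cite[Section VII.10]{brown}, the fixed set of an element of prime order $q$ on a finite-dimensional contractible complex is $\F_q$-acyclic. Here it is discrete, so it is a single point, and this point is fixed by the centralizer of the element. Every nontrivial element of finite order has a power of prime order, so the first assertion follows.

A nontrivial finite subgroup is therefore a $p$-group. It centralizes a nontrivial element, and hence is cyclic. An infinite virtually cyclic subgroup has no nontrivial finite normal subgroup, since centralizers of nontrivial torsion elements are finite. It is thus infinite cyclic or infinite dihedral, and the second case is impossible because $p$ is odd.
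\end{proof}

Suppose that $h\neq1$ has finite order and moves the vertices $a$ and $b$ by at most $R$. Then $a^{-1}b$ conjugates one nontrivial torsion element of length at most $R$ to another. By Lemma~\ref{lem:torsion} there are finitely many such conjugators. Hence
\begin{equation}\label{eq:fixed}
 |a-b|\ \text{is bounded in terms of $G$ and $R$.}
\end{equation}

\medskip
\noindent\textbf{Necks and free splittings.} Let $H$ be nonelementary. A vertex $o$ is an \emph{$r$-neck} of $H$ if $\Lambda(H)$ is the disjoint union of two nonempty sets, called the \emph{sides}, such that $(\xi|\eta)_o\leq3\delta$ for points on different sides and $(\xi|\eta)_o\geq r$ for points on the same side. For $r>3\delta$ the vertex $o$ determines this partition, and both sides are open and closed. A line \emph{crosses} the neck if its ends lie on different sides. For $r$ larger than a constant, \eqref{eq:hyp} gives the following facts.
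\begin{enumerate}
\item[(N1)] A line that crosses the neck passes within $4\delta$ of $o$. Every other line stays at distance at least $r-\delta$ from $o$.
\item[(N2)] Every vertex of $Z(H)$ within $r/2$ of $o$ is $O(1)$-close to every line that crosses the neck.
\item[(N3)] A line with both ends on one side is at distance at least $r$ from a line with both ends on the other.
\end{enumerate}

\begin{lemma}\label{lem:neck}
Assume \textup{(A1)}. There is a constant $r_0$ such that the following hold for every nonelementary subgroup $H$ and every $r\geq r_0$.
\begin{enumerate}
\item[(a)] If a vertex $o$ of a line $\ell$ is not an $r$-neck, then some fork within $\delta$ of $\ell$ lies within $r+r_0$ of $o$.
\item[(b)] If $o$ is an $r$-neck, then $H$ acts with trivial edge stabilizers on a tree whose edges are the $H$-translates of the partition at $o$. An element $g\in H$ of infinite order is hyperbolic on this tree if and only if some edge separates its two fixed points in $\Lambda(H)$. In that case such edges form its invariant line. If $g$ fixes a vertex of the tree, its fixed points lie on the side of each edge that faces this vertex.
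\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\xi,\eta$ be the ends of $\ell$ and suppose there is no such fork. For any other $\zeta\in\Lambda(H)$, a triangle with side $\ell$ and third vertex $\zeta$ gives a fork within $\delta$ of $\ell$. This fork is further than $r+r_0$ from $o$, in the direction of $\xi$ or of $\eta$. For $r_0$ large, either $(\zeta|\xi)_o$ or $(\zeta|\eta)_o$ is therefore at least $r+\delta$. Put $\zeta$ with $\xi$ or with $\eta$ accordingly. Since $(\xi|\eta)_o\leq\delta$, the first inequality in \eqref{eq:hyp} shows that $o$ is an $r$-neck.

(b) The translates of the partition are nested. Otherwise there are translates $o',o''$ of $o$ such that each side of $o'$ contains both ends of a line crossing $o''$. These two lines both pass within $4\delta$ of $o''$, contrary to (N3).

Let $A\subseteq B$ be sides of translates of $o$. Choose distinct $\xi,\xi'\in A$ and distinct $\eta,\eta'\in\Lambda(H)\setminus B$. If $ho$ has a side between $A$ and $B$, then $ho$ is within $4\delta$ of both $[\xi,\eta]$ and $[\xi',\eta']$. These lines have no common end, so there are finitely many such $h$. By Dunwoody's theorem \cite[Theorem 2.1]{dunwoody}, a nested family of partitions with this finiteness property is the edge set of a tree. Taking $A=B$, we also see that the edge stabilizers are finite.

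Let $h$ stabilize the partition at $o$. Its order is odd, so it preserves a side $A$, and with it the function $f(z)=\inf\{(\xi|\xi')_z:\xi,\xi'\in A\}$. Let $\ell$ be a crossing line, parametrized towards $A$. Then $f(\ell(t))=\max\{0,t_0-t\}+O(1)$ for some $t_0$. Let $z\in\ell$ be within $r/2$ of $o$. By (N2), $z$ is $O(1)$-close to every crossing line, and hence so is $hz$. Since $f(hz)=f(z)\geq r/2-O(1)$, we obtain $|z-hz|=O(1)$. For $r_0$ large, \eqref{eq:fixed} forces $h=1$.

Finally, let $g$ have infinite order, with attracting and repelling points $g^+$ and $g^-$. A side $A$ contains $g^+$ and not $g^-$ if and only if $g^jA\subsetneq A$ for some $j>0$. This says that $g$ is hyperbolic and that the edge lies on its invariant line. If $g$ fixes a vertex and $A$ faces away from it, the sides $g^jA$ are pairwise disjoint, because edge stabilizers are trivial. Hence $A$ contains neither $g^+$ nor $g^-$.
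\end{proof}

\section{Killing a power}

Let $G$ and $u$ be as in the proposition. By Lemma~\ref{lem:torsion}, $\langle u\rangle$ is a maximal elementary subgroup. Put $K=\ncl{u^n}$, $\bar G=G/K$, and $\bar X=K\backslash X$. A bar denotes the image in $\bar G$ or $\bar X$.

\medskip
\noindent\textbf{Axes.} For a coset $g\langle u\rangle$, the \emph{axis} $Y$ is the set of vertices on geodesics joining the fixed points of $u_Y=gug^{-1}$. The stabilizer of $Y$ is $\langle u_Y\rangle$. Parametrize one of these geodesics by arc length, and let $t_Y(a)$ be the parameter of a point on it nearest to $a$. Then $u_Y^n$ shifts $t_Y$ by $\pm L+O(1)$, where $L$ is $n$ times the stable translation length of $u$. The \emph{overlap} $\ov(Y,S)$ is the diameter of $t_Y(S)$. We use the following standard facts.
\begin{enumerate}
\item[(Y1)] The values of $t_Y$ on a geodesic $[a,b]$ lie within $O(1)$ of the interval between $t_Y(a)$ and $t_Y(b)$. If this interval is longer than a suitable constant, then $[a,b]$ runs $O(1)$-close to the corresponding part of $Y$, and
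\[
 |a-b|=\dist(a,Y)+|t_Y(a)-t_Y(b)|+\dist(b,Y)+O(1).
\]
In particular, if $|t_Y(a)-t_Y(b)|$ exceeds $L/2$ by a suitable constant, one of the vertices $u_Y^{\pm n}b$ is nearer to $a$ than $b$ is.
\item[(Y2)] There is a constant $D\geq4\delta$ with the following property. If $\ov(Y,Z(H))$ exceeds a suitable constant, every vertex of $Y$ whose parameter lies between two values of $t_Y$ on $Z(H)$ is within $D$ of $Z(H)$.
\item[(Y3)] Distinct axes have overlap $O(1)$. The number of axes meeting a ball of radius $R$ is bounded by a number $N(R)$.
\end{enumerate}
Fix an integer $M\geq\max\{2,2CN(\delta)\}$ and put $\eps=1/(8M)$. From now on $n$ is a power of $p$, sufficiently large in terms of $G$, $u$, and $\eps$. We quote three results on the quotient.
\begin{enumerate}
\item[(Q1)] The group $\bar G$ is hyperbolic and $\bar u$ has order $n$ \cite{olshanskii}, \cite[Theorem 1.1 and Corollary 1.2]{osin}.
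\item[(Q2)] The group $K$ is free, with basis $\{tu^nt^{-1}\}$, where $t$ runs over a suitable left transversal of $\langle u\rangle K$ in $G$ \cite{sun}.
\item[(Q3)] For every vertex $a$ and every $1\neq k\in K$, some axis $Y$ satisfies $|t_Y(a)-t_Y(ka)|\geq(1-\eps)L$.
\end{enumerate}
The last statement is Greendlinger's lemma for hyperbolic groups \cite[Lemmas 4.1 and 6.6]{olshanskii}. It says that a geodesic from $a$ to $ka$ follows an arbitrarily large proportion of a path labelled $u^{\pm n}$, at a distance independent of $n$.

We verify (A1) for $\bar G$. By (Q2), $K$ is torsion-free. It therefore acts freely on $E$, and each $\bar u_j$ has order $n_j$. The complex $K\backslash E$ is aspherical, so it is homotopy equivalent to a wedge of circles indexed by the basis in (Q2). The new discs are attached along loops freely homotopic to these circles, one disc for each circle. The resulting complex is contractible.

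\medskip
\noindent\textbf{Geodesics in the quotient.} We show that a geodesic is not much shortened in $\bar X$ unless it contains almost all of a relator.

\begin{lemma}\label{lem:geodesic}
If $\ov(Y,[a,b])\leq(1-3\eps)L$ for every axis $Y$, then $|a-b|\leq(2/\eps)\,|\bar a-\bar b|$.
\end{lemma}
\begin{proof}
We use induction on $|\bar a-\bar b|$. Lift a geodesic of $\bar X$ to a geodesic $\beta$ from $b$ to $ka$, where $k\in K$. If $k=1$, the two distances are equal. Otherwise take $Y$ as in (Q3), and choose the sign of $t=\pm t_Y$ so that $t(ka)-t(a)\geq(1-\eps)L$. No point of $Ka$ is nearer to $b$ than $ka$, so $|t(ka)-t(b)|\leq L/2+O(1)$ by (Y1). Together with the hypothesis, this gives
\[
 (1/2-\eps)L-O(1)\leq t(b)-t(a)\leq(1-3\eps)L.
\]
Hence there are vertices $a'\in[a,b]$ and $b'\in\beta$ that are $O(1)$-close to the points of $Y$ with parameters $t(a)$ and $t(a)+(1-\eps)L$. Put $h=\dist(b,Y)$. Then
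\[
 |\bar a'-\bar b'|\leq\eps L+O(1),\qquad |b-b'|\geq h+2\eps L-O(1),\qquad |a'-b|\leq h+L.
\]
Since $|\bar a-\bar b'|=|\bar a-\bar b|-|b-b'|$, we have $|\bar a-\bar a'|\leq|\bar a-\bar b|-h-\eps L/2$. The induction hypothesis, applied to $[a,a']$, gives
\[
 |a-b|\leq(2/\eps)\bigl(|\bar a-\bar b|-h-\eps L/2\bigr)+h+L\leq(2/\eps)\,|\bar a-\bar b|.\qedhere
\]
\end{proof}

\medskip
\noindent\textbf{Closing axes.} Fix a finitely generated nonelementary subgroup $\bar H$ of $\bar G$. A \emph{lift} is a finitely generated subgroup $H\leq G$ mapping onto $\bar H$. A lift is not cyclic, so it is nonelementary by Lemma~\ref{lem:torsion}, and (A2) applies to it. An axis $Y$ is \emph{closed} for $H$ if $u_Y^n\in H$. Its ends then lie in $\Lambda(H)$. It is \emph{exact} if $H\cap\langle u_Y\rangle=\langle u_Y^n\rangle$. If $Y$ is closed but not exact, then $u_Y^n$ is a $p$th power in $H$, because $n$ is a power of $p$. Thus only exact axes matter for $d(H)$.

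Suppose that $k$ of the $H$-orbits of exact axes have the following property: within distance $R$ of the axis $Y$ there are at least $s$ forks that are pairwise inequivalent under $\langle u_Y^n\rangle$. Counting the $H$-orbits of pairs formed by an axis and a fork within $R$ of it, we obtain
\begin{equation}\label{eq:count}
 ks\leq N(R)\,v(H)\leq CN(R)\,d(H).
\end{equation}

\begin{lemma}\label{lem:close}
There is a lift $H$ for which every axis $Y$ with $\ov(Y,Z(H))\geq L/2$ is closed.
\end{lemma}
\begin{proof}
Fix $r\geq r_0$, independent of $n$ and large compared with $D$ and the constants in (N2) and (Y3). Call an $r$-neck of a lift $H$ \emph{free} if no closed axis passes within $D$ of it. Let $\Phi(H)$ be the number of $H$-orbits of free necks. It is finite, since $H$ is quasiconvex.

Suppose that $\ov(Y,Z(H))\geq L/2$, and put $H'=\langle H,u_Y^n\rangle$, which is again a lift. We claim that every free neck $o$ of $H'$ is an $H'$-translate of a free neck of $H$. Call two points of $\Lambda(H')$ equivalent if no $H'$-translate of the partition at $o$ separates them. The two ends of $Y$ are equivalent by (N1), because $Y$ is closed for $H'$ and $o$ is free. Suppose that $\Lambda(H)$ also lies in one class. The two classes coincide, since otherwise (N3) would keep $Y$ at distance at least $r>D$ from $Z(H)$, contrary to (Y2). This class is invariant under $H$ and under $u_Y^n$. It is therefore dense in $\Lambda(H')$, although it lies on one side of $o$. This contradiction shows that the partition at some translate of $o$ separates $\Lambda(H)$. That translate is a free neck of $H$, as claimed. Consequently $\Phi(H')\leq\Phi(H)$, and the inequality is strict if $Y$ passes within $D$ of a free neck of $H$.

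Choose a lift $H_0$ with $\Phi(H_0)$ least. If the lemma fails, there is an infinite strictly increasing chain $H_{j+1}=\langle H_j,u_{Y_j}^n\rangle$, where $Y_j$ is not closed for $H_j$ and $\ov(Y_j,Z(H_j))\geq L/2$. All the $H_j$ have the same value of $\Phi$. Hence no free neck of $H_j$ lies within $D$ of $Y_j$.

Take a stretch of $Y_j$ of length $L/4$ in the middle of the overlap, and let $z$ be a vertex of this stretch. By (Y2), some $o\in Z(H_j)$ is within $D$ of $z$. Suppose that $o$ is an $r$-neck. It is not free, so a closed axis $Y'$ passes within $D$ of it, and $Y'$ crosses it by (N1). By (Y2) and (N2), the part of $Y_j$ within $r/4$ of $z$ is $O(1)$-close to $Y'$. Then (Y3) gives $Y'=Y_j$, which is not closed. Hence $o$ is not an $r$-neck, and by Lemma~\ref{lem:neck}(a) the vertex $z$ is within $O(1)$ of a fork of $H_j$. Thus within $O(1)$ of $Y_j$ there are at least $cn$ forks, pairwise inequivalent under $\langle u_{Y_j}^n\rangle$, where $c>0$ depends only on $G$ and $u$. They remain forks of all later subgroups in the chain.

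Let $k_j$ be the number of $H_j$-orbits represented by those of $Y_0,\ldots,Y_{j-1}$ that are exact for $H_j$. Then $d(H_j)\leq d(H_0)+k_j$. For $n$ large, \eqref{eq:count} gives $k_j\leq d(H_j)/2$. Hence $d(H_j)\leq2d(H_0)$, and $v(H_j)$ is bounded independently of $j$.

Every vertex of $Z(H_j)$ is within $O(1)$ of a fork, or is a free neck, or is within $D$ of a closed axis. A closed axis passes within $\delta$ of a fork and is invariant under $u_Y^n$, so each of its vertices is within $L+O(1)$ of a fork. It follows that the number of $H_j$-orbits in $Z(H_j)$ is bounded independently of $j$. Fix $z_0\in Z(H_0)$. Any two points of $Z(H_j)$ are joined by a chain in $Z(H_j)$ with steps of length $O(1)$. Therefore $H_j$ is generated by elements that move $z_0$ by a bounded distance. There are finitely many such subgroups, which contradicts the strict increase of the chain.
\end{proof}

\medskip
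\noindent\textbf{Discarding axes.} The lift in Lemma~\ref{lem:close} may have many more exact axes than $d(\bar H)$. We remove those that pass through long necks. The removed axes may still have a long overlap with the lift, but it falls short of the whole relator by a definite proportion.

\begin{lemma}\label{lem:open}
There is a lift $H$ such that
\begin{enumerate}
\item[(a)] every axis $Y$ that is not closed satisfies $\ov(Y,Z(H))\leq(1-4\eps)L$;
\item[(b)] the number of $H$-orbits of exact axes is at most $d(H)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lifts satisfying (a) exist by Lemma~\ref{lem:close}. Choose one with $d(H)$ least. Put $R=3\eps L$, and suppose that a vertex $o$ of an exact axis $Y$ is an $R$-neck. Consider the tree of Lemma~\ref{lem:neck}(b). By (N2) and (Y3), $Y$ is the only closed axis that crosses $o$. Hence the edges separating the ends of $Y$ are precisely the translates of the partition at $o$ by $H\cap\langle u_Y\rangle=\langle u_Y^n\rangle$. Thus $u_Y^n$ has translation length one on the tree, and the quotient graph is a loop. The edge stabilizers are trivial, so
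\[
 H=H_*\ast\langle u_Y^n\rangle,
\]
where $H_*$ is the stabilizer of a vertex $w$ on the invariant line of $u_Y^n$. The group $H_*$ is a lift, and $d(H_*)=d(H)-1$. Fixed points of elements of infinite order are dense in $\Lambda(H_*)$. By Lemma~\ref{lem:neck}(b), $\Lambda(H_*)$ therefore lies on the side of each edge that faces $w$.

We show that $H_*$ satisfies (a). Let $Y'$ be an axis that is not closed for $H_*$. There are three cases.

\noindent (i) It is not closed for $H$. Then the bound follows from $Z(H_*)\subseteq Z(H)$.

\noindent (ii) It is closed for $H$ and is not an $H$-translate of $Y$. No edge separates its ends, so $u_{Y'}^n$ fixes a vertex of the tree. This vertex is not $w$, and an edge between it and $w$ separates the ends of $Y'$ from $\Lambda(H_*)$. By (N3) and (Y2), $\ov(Y',Z(H_*))=O(1)$.

\noindent (iii) It is an $H$-translate of $Y$. Translates of $o$ occur along $Y'$ at intervals of $L+O(1)$. By (N1), $Z(H_*)$ stays at distance at least $R-\delta$ from all of them. Hence (Y2) gives
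\[
 \ov(Y',Z(H_*))\leq L-2R+O(1)\leq(1-4\eps)L.
\]

This contradicts the choice of $H$. Thus no exact axis contains an $R$-neck. By Lemma~\ref{lem:neck}(a), the forks within $\delta$ of an exact axis $Y$ have parameters in every open interval of length $7\eps L$. An interval of length $7L/8$ contains $M$ disjoint intervals of this kind. So there are at least $M$ such forks that are pairwise inequivalent under $\langle u_Y^n\rangle$. Since $M\geq2CN(\delta)$, assertion (b) follows from \eqref{eq:count}.
\end{proof}

\medskip
\noindent\textbf{Homology and forks of the image.} We verify (A2) for $\bar G$. Take $H$ as in Lemma~\ref{lem:open}, and let $K_H$ be the normal subgroup of $H$ generated by the $u_Y^n$ with $Y$ closed. Call a geodesic $[a,b]$ with $a,b\in Z(H)$ \emph{reduced} if no point of $K_Hb$ is nearer to $a$ than $b$ is. By (Y1), its overlap with a closed axis is at most $L/2+O(1)$. By Lemma~\ref{lem:open}(a), its overlap with any other axis is at most $(1-4\eps)L+O(1)$. Hence Lemma~\ref{lem:geodesic} applies to all its subpaths. Its image is a uniform quasigeodesic in $\bar X$, and
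\begin{equation}\label{eq:embed}
 \dist(a,K_Hb)\leq(2/\eps)\,|\bar a-\bar b|\qquad(a,b\in Z(H)).
\end{equation}
Any two points in the image of $Z(H)$ are thus joined by a uniform quasigeodesic lying $O(1)$-close to that image. It follows that $\bar H$ is quasiconvex. Taking $b\in(H\cap K)a$ in \eqref{eq:embed} gives $H\cap K=K_H$, so $\bar H=H/K_H$. Each orbit of exact axes lowers $d$ by at most one, and the other closed axes do not lower it. By Lemma~\ref{lem:open}(b),
\begin{equation}\label{eq:homology}
 d(\bar H)\geq d(H)/2.
\end{equation}

It remains to compare forks. In the rest of this section, $c$ denotes constants that depend on $G$, $u$, and $n$, but not on $\bar H$. Let $\bar w$ be a fork of $\bar H$. Approximate the three ideal vertices defining it by points in the image of $Z(H)$, arbitrarily far from $\bar w$. Join these points in pairs by the images of reduced geodesics $\gamma_1,\gamma_2,\gamma_3$. All three images pass within $c$ of $\bar w$. Choose $o\in Z(H)$ with $|\bar o-\bar w|\leq c$. By \eqref{eq:embed}, after translating each $\gamma_j$ by an element of $K_H$ we may assume that it passes within $c$ of $o$.

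Suppose that $o$ is an $r$-neck, with $r$ large compared with $c$, and take the three points much further than $r$ from $\bar w$. Let $\ell$ be a line crossing the neck. Each $\gamma_j$ stays $O(1)$-close to $Z(H)$. By (N2), it follows $\ell$ to distance $r/3$ from $o$ in both directions. A vertex $o'\in\ell$ at distance about $r/4$ from $o$ is therefore $O(1)$-close to all three $\gamma_j$. Its image is within $c$ of all three sides of the triangle, and hence within $c$ of $\bar w$. On the other hand, Lemma~\ref{lem:geodesic}, applied along $\gamma_1$, gives $|\bar o-\bar o'|\geq\eps r/8-c$. Hence $r$ is bounded by a constant.

By Lemma~\ref{lem:neck}(a), every fork of $\bar H$ is thus within $c$ of the image of a fork of $H$. Together with (A2) for $G$ and \eqref{eq:homology}, this gives
\[
 v(\bar H)\leq c\,v(H)\leq cC\,d(H)\leq2cC\,d(\bar H).
\]
The proposition is proved.\qed

\section{The limit group}

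\noindent\textbf{The sequence of quotients.} The presentation of the free group $G_0=\langle x,y\rangle$ with no relators is admissible. Its Cayley graph is a tree, and its finitely generated subgroups are quasiconvex. The forks of a subgroup $H$ lie within $O(1)$ of the branch vertices of its minimal invariant subtree. These vertices form at most $2d(H)-2$ orbits, since $d(H)$ is the rank of $H$.

Enumerate the words in $x$ and $y$. Suppose that an admissible presentation of $G_i$ has been constructed. Its relators are $p$th powers, so $G_i$ maps onto $(\Z/p)^2$. By Lemma~\ref{lem:torsion}, $G_i$ is nonelementary, and hence it has elements of infinite order. Take the first word of infinite order. Its maximal elementary subgroup is infinite cyclic, and we let $u_{i+1}$ be a generator. The proposition gives a power $n_{i+1}$ of $p$ for which $G_{i+1}=G_i/\ncl{u_{i+1}^{n_{i+1}}}$ is admissible. Put
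\[
 G_\infty=\langle x,y\mid u_1^{n_1},u_2^{n_2},\ldots\rangle.
\]
Every word has finite order in some $G_i$. By Lemma~\ref{lem:torsion}, $G_\infty$ is a $p$-group.

\medskip
\noindent\textbf{Centralizers and infinitude.} Let $1\neq a\in G_\infty$. After conjugation we may assume that $a$ is a power of some $u_j$. If $b$ commutes with $a$, then a word representing $b$ commutes with this power in some $G_i$ with $i\geq j$. By Lemma~\ref{lem:torsion}, $b\in\langle u_j\rangle$. Thus the centralizer of $a$ is the finite cyclic group $\langle u_j\rangle$, which proves (a). If $G_\infty$ were finite, it would have nontrivial centre and so would be cyclic by (a). This is impossible, since it maps onto $(\Z/p)^2$.

\medskip
\noindent\textbf{Finite quotients of subgroups.} Let $1\neq H\leq G_\infty$ be generated by finitely many words, and let $H_i\leq G_i$ be generated by the same words. Then $H$ is the direct limit of the nontrivial groups $H_i$ under epimorphisms. If $H_i$ is elementary, it is infinite cyclic or a cyclic $p$-group, and $d(H_i)=1$. Otherwise $d(H_i)\geq1$ by (A2). The spaces $H_i/[H_i,H_i]H_i^p$ are therefore nonzero and finite-dimensional, and the maps between them are onto. These maps are eventually isomorphisms, and their limit is $H/[H,H]H^p$. Hence $H$ has a quotient of order $p$. This proves (b) and the theorem.\qed

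\medskip
By the theorem of Shunkov~\cite{shunkov} and of Kegel and Wehrfritz~\cite{kw}, a locally finite group with the minimal condition on abelian subgroups is a Chernikov group. The group $G_\infty$ has this minimal condition, and it is not a Chernikov group because it is not locally finite. So that theorem also fails for periodic locally graded groups.

\section*{Acknowledgments}
The limit construction and the control of centralizers follow Gromov~\cite{gromov}, Olshanskii~\cite{olshanskii}, and Delzant~\cite{delzant}. Attaching relators to the core of a subgroup until none is nearly readable is the idea of the perimeter method of McCammond and Wise~\cite{mw}. Removing long unbranched arcs goes back to Arzhantseva and Olshanskii~\cite{ao}. Condition (A2) is a coarse counterpart, modulo $p$, of the uniform negative immersions of Louder and Wilton~\cite{lw}.

\end{document}
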